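\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\RSS}{\mathrm{RSS}}
\newcommand{\bX}{\mathbf X}
\newcommand{\bD}{\mathbf D}
\newcommand{\by}{\mathbf y}
\newcommand{\br}{\mathbf r}
\newcommand{\bu}{\mathbf u}
\newcommand{\bx}{\mathbf x}
\newcommand{\be}{\mathbf e}
\newcommand{\bbeta}{\boldsymbol\beta}
\newcommand{\beps}{\boldsymbol\varepsilon}
\begin{document}
\title{Exact Asymptotics of Stepwise Regression and Its Variance Estimators in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Stepwise regression is one of the oldest methods of variable selection. With more predictors than observations, its theory has consisted mainly of bounds and sufficient conditions. We give an exact theory for Gaussian designs. For every sample size, dimension and design covariance, the residual correlations of orthogonal matching pursuit are distributed as a projection of one Brownian motion, whose clock is the reciprocal of the training error. For independent predictors in ultrahigh dimension, this gives a sharp screening threshold and explicit limits for the naive and refitted cross-validation estimators of the noise variance. Our main result treats dimension, sparsity and model size all proportional to the sample size. The paths of forward stepwise regression and of orthogonal matching pursuit then converge to the solution of a one-dimensional free boundary problem, which we prove is unique. The solution determines the spurious correlation, the biases of both variance estimators and the false discovery proportion. Without noise, it determines the recovery transition of orthogonal matching pursuit.
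\end{abstract}

\section{Introduction}

Stepwise regression adds one predictor at a time, refits by least squares, and reports the residual variance of the final model. When predictors are plentiful, some of those added merely fit the realized noise. Fan, Guo and Hao (2012) showed that this spurious correlation can make the reported variance far too small. Their remedy, refitted cross-validation (RCV), selects on one half of the data and refits on the other. They proved that RCV matches the oracle if the selector retains every relevant variable. They also bounded the order of the naive bias and found it exactly when one variable is fitted to pure noise. For longer stepwise runs they relied on simulation. This leaves two basic questions. How much noise does stepwise regression fit, and how much signal does it find?

For the LASSO such questions have exact answers (Bayati and Montanari, 2012; Su, Bogdan and Cand\`es, 2017). For forward stepwise regression (FS) and its close relative, orthogonal matching pursuit (OMP), less is known. Wang (2009) and Ing and Lai (2011) gave conditions for sure screening. Tropp and Gilbert (2007), Zhang (2011) and Fletcher and Rangan (2012) gave conditions for sparse recovery. Su (2018) located the first false selection. Fan, Shao and Zhou (2018) approximated the law of the best subset spurious correlation for subsets of size $s$ with $s\log(pn)=o(n^{1/7})$. When the number of steps is proportional to the sample size $n$, the evidence is largely numerical; see Donoho and Stodden (2006), Nakanishi-Ohno et al.\ (2016) and Hastie, Tibshirani and Tibshirani (2020). Donoho et al.\ (2012) studied a stagewise variant with a fixed number of stages. To our knowledge, no exact limit has been established for FS or OMP themselves in this regime. The stepwise fit does not minimize a convex criterion, and it takes of order $n$ steps, each decided by the largest of $p$ dependent statistics.

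The model with no signal and independent standard normal predictors shows the way forward. Attach an independent Brownian motion to each predictor, and start a clock at $n$ divided by the total sum of squares. At step $k$, remove the remaining path that is farthest from zero. Then advance the clock by its squared distance divided by an independent $\chi^2_{n-k}$ variable. The removed paths have the law of the variables selected by OMP, and the clock has the law of $n$ divided by the residual sum of squares. This is exact for all $n$ and $p$. A signal gives each path a drift proportional to its coefficient. In the limit, the removals trace a boundary, which is determined jointly with the drift.

Several ideas used below have precedents. The exact law is an adaptively pivoted form of the decomposition of Bartlett (1933). Similar Gaussian conditioning appears in Bolthausen (2014) and Joseph and Barron (2014). Fletcher and Rangan (2012) found a Brownian motion in the correlations of the irrelevant variables along an oracle run of OMP. Our representation covers all variables and the actual run, mistakes included. Finding a boundary from a prescribed exit law is the inverse first-passage problem (Anulova, 1980). Chen et al.\ (2011) wrote it as an obstacle problem, Beiglb\"ock et al.\ (2018) obtained barriers from pairwise comparisons of paths, and Klump (2023) studied a particle approximation. In our problem the drift depends on which paths have exited, so uniqueness needs a new argument.

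Section 2 gives the exact law and solves an ultrahigh dimensional model. Section 3 contains the main results, Theorems 3 and 4, and their applications. Section 4 discusses their scope. The proofs are in the Appendix.

\section{Insights into stepwise selection in ultrahigh dimension}

We observe
\[
\by=\bX\bbeta+\beps ,
\]
where the $n\times p$ matrix $\bX$ has independent $N(0,\Sigma)$ rows and $\beps\sim N(0,\sigma^2I_n)$ is independent of $\bX$. Let $S_k=\{j_1,\dots,j_k\}$ be the variables selected in $k$ steps. Let $\br_k$ be the least squares residual on $S_k$, and put $\RSS_k=\|\br_k\|^2$. FS chooses $j_{k+1}$ to minimize $\RSS_{k+1}$. OMP chooses it to maximize $|\bX_j^T\br_k|$.

The naive variance estimator is $\hat\sigma_k^2=\RSS_k/(n-k)$. The estimator $\hat\sigma^2_{\rm RCV}$ selects $k$ variables on each half of the sample, computes the least squares variance estimate with those variables on the other half, and averages the two results.

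The useful coordinates are
\[
\tau_k=\frac n{\RSS_k},\qquad z_{k,j}=\frac{\sqrt n\,\bX_j^T\br_k}{\RSS_k}.
\]
Give the response the index $0$ and set $z_{k,0}=\sqrt n$. Let $\Gamma$ be the covariance matrix of a row $(Y,X_1,\dots,X_p)$ of the data, and let $A_k=\{0\}\cup S_k$. With $o=(\sqrt n,0,\dots,0)^T$, define
\[
\Pi_A(x)=x-\Gamma_{\cdot A}\Gamma_{AA}^{-1}(x_A-o_A),\qquad x\in\mathbb R^{p+1}.
\]
This is a projection onto the set where $x_A=o_A$.

\begin{theorem}
Assume condition (A1) in the Appendix. Consider OMP, or any rule that chooses $j_{k+1}$ from $(z_l,\tau_l)_{l\le k}$. Let $B$ be a Brownian motion in $\mathbb R^{p+1}$ with covariance $\Gamma$, and let $\chi_n^2,\chi^2_{n-1},\dots$ be independent chi-square variables, independent of $B$. For as long as $k<n$ and $\Gamma_{A_kA_k}$ is invertible, $(z_k,\tau_k,j_k)_k$ has the law of the recursion
\begin{equation}\label{exact}
\tau_0=\frac n{\Gamma_{00}\chi_n^2},\qquad z_k=\Pi_{A_k}\{B(\tau_k)\},\qquad
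\tau_k=\tau_{k-1}+\frac{z_{k-1,j_k}^2}{w_k\chi^2_{n-k}},
\end{equation}
run with the same rule. Here $w_k=\mathrm{var}(X_{j_k}\mid Y,X_{S_{k-1}})$.
\end{theorem}

For $\Sigma=I_p$, write $v_k=\sigma^2+\sum_{j\notin S_k}\beta_j^2$. Then $w_k=v_k/v_{k-1}$, and for $j\notin S_k$
\begin{equation}\label{iso}
z_{k,j}=B_j(\tau_k)+\frac{\beta_j}{v_k}\Big\{\sqrt n-\sum_{i\notin S_k}\beta_iB_i(\tau_k)-\sigma B_*(\tau_k)\Big\},
\end{equation}
where $B_*,B_1,\dots,B_p$ are independent standard Brownian motions.

In ultrahigh dimension the recursion can be solved. Suppose that $s$ coefficients satisfy $\beta_j^2=\theta/s$, the others vanish, and $n\sim2\alpha s\log(p/s)$. This is condition (A2). The case $\theta=0$ is the null model.

\begin{theorem}
Assume (A1) and (A2). Run OMP for $k$ steps, where $k/s\to x\in(0,\infty)$, and let $N_k$ count the relevant variables selected. The following limits hold in probability.
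\begin{enumerate}
\item If $\alpha\theta>\theta+\sigma^2$, then $N_k/s\to\min(x,1)$ and
$\hat\sigma_k^2\to\{\sigma^2+\theta(1-x)_+\}e^{-(x-1)_+/\alpha}$.
\item If $\alpha\theta<\theta+\sigma^2$, then $N_k/s\to0$ and
$\hat\sigma_k^2\to(\sigma^2+\theta)e^{-x/\alpha}$.
\end{enumerate}
\end{theorem}

Screening is therefore all or nothing, with threshold $n=2(1+\sigma^2/\theta)s\log(p/s)$. Above the threshold, the naive estimator is consistent only for $x=1$. On a half sample, $\alpha$ becomes $\alpha/2$, and refitting estimates $v_k$. Hence, for every $x\ge1$, RCV is consistent if $\alpha\theta>2(\theta+\sigma^2)$. It converges to $\sigma^2+\theta$ if the inequality is reversed. In this model, protection against overfitting costs exactly a factor of two in sample size.

\section{Stepwise regression and a free boundary problem}

\subsection{The limiting path}

Now let $\Sigma=I_p$ and $p/n\to\gamma>1$. Suppose the scaled coefficients $b_j=\sqrt n\beta_j$ are bounded and their empirical law converges to $\pi$. This is condition (A3). Relevant and irrelevant variables now compete at every step.

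Let $b\sim\pi$, let $B$ be an independent standard Brownian motion, and put $\tau_*=1/(\sigma^2+\gamma Eb^2)$. For a drift $\mu$ and a boundary $\lambda$ on $[\tau_*,\infty)$, define
\begin{align*}
Z_\tau&=b\mu(\tau)+B_\tau,& T&=\inf\{\tau\ge\tau_*:|Z_\tau|\ge\lambda(\tau)\},\\
t(\tau)&=\gamma P(T\le\tau),& v(\tau)&=\sigma^2+\gamma E(b^2;T>\tau).
\end{align*}
The process $Z$ describes the residual correlation of a typical variable, and $T$ is the time at which it is selected. The function $t$ counts steps in units of $n$, and $v-\sigma^2$ is the signal not yet selected.

We call $(\mu,\lambda)$ a \emph{solution} if $\mu$ is locally Lipschitz with $\mu(\tau_*)=\tau_*$, $\lambda$ is lower semicontinuous with values in $(0,\infty]$, $t<1$, $v>0$, and for every $\tau\ge\tau_*$
\begin{equation}\label{fb}
\begin{split}
\gamma E(Z_T^2;T\le\tau)&=\int_{\tau_*}^\tau\{1-t(u)\}\,du,\\
\gamma E(bZ_T;T\le\tau)&=\int_{\tau_*}^\tau v(u)\,d\mu(u).
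\end{split}
\end{equation}
Where $\lambda$ is finite and continuous, the first equation reads $dt/d\tau=(1-t)/\lambda^2$. The second says that selecting a relevant variable with the correct sign strengthens the drift of those that remain.

\begin{theorem}
Let $\gamma>1$ and $\sigma\ge0$. Let $\pi$ have bounded support, with $\sigma^2+\gamma Eb^2>0$. Then (\ref{fb}) has exactly one solution. The function $t$ is continuous and increases strictly from $0$ to a limit $t_\infty\le1$. If $\sigma>0$, then $t_\infty=1$.
\end{theorem}

\begin{theorem}
Assume (A1) and (A3). Consider FS with $\sigma>0$, or OMP with $\sigma\ge0$. Let $k/n\to t(\tau)$ for some $\tau\in[\tau_*,\infty)$. Then, in probability,
\[
\frac{\RSS_k}n\to\frac1\tau,\qquad v_k\to v(\tau),\qquad
\frac1p\sum_{j\notin S_k}f(b_j,z_{k,j})\to E\{f(b,Z_\tau);T>\tau\}
\]
for every bounded continuous $f$.
\end{theorem}

With noise, Theorem 4 covers every model size $k\sim xn$ with $x<1$. It needs no sparsity and no lower bound on the nonzero coefficients. It also shows that FS and OMP have the same limit, although they need not choose the same variables.

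\subsection{Applications}

\emph{(a) Variance estimation and spurious correlation.} Write $t^{-1}$ for the inverse of $t$. Let $\bar t$ and $\bar v$ belong to the solution in which $\gamma$ and $b$ are replaced by $2\gamma$ and $b/\sqrt2$.

\begin{corollary}
Assume (A1), (A3) and $\sigma>0$, and let $k/n\to x$. For both FS and OMP, in probability,
\[
\hat\sigma_k^2\to\frac1{(1-x)\,t^{-1}(x)}\quad(x<1),\qquad
\hat\sigma^2_{\rm RCV}\to\bar v\{\bar t^{-1}(2x)\}\quad(x<1/2).
\]
The second limit exceeds $\sigma^2$ unless $b=0$ almost surely.
\end{corollary}

For $\bbeta=0$, the squared spurious multiple correlation $1-\RSS_k/\RSS_0$ tends to $1-\tau_*/t^{-1}(x)$. This is the high dimensional limit of the stepwise experiment in Figure 2 of Fan, Guo and Hao (2012).

\emph{(b) False discoveries.} Suppose also that the proportion of zero coefficients tends to $\pi(\{0\})\in(0,1)$. At step $k\sim nt(\tau)$, with $\tau>\tau_*$, Theorem 4 shows that the false discovery proportion tends to $P(b=0\mid T\le\tau)$. The proportion of relevant variables found tends to $P(T\le\tau\mid b\ne0)$. Every value of $b$ has a positive chance of exiting by time $\tau$ and a positive chance of surviving. So false discoveries occur at every stage, and with noise the sure screening property fails at every $x<1$.

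\emph{(c) Noiseless recovery.} Without noise, $\tau$ can become infinite before $t$ reaches one. This is the recovery transition.

\begin{corollary}
Assume (A1), (A3) and $\sigma=0$, with the nonzero $|b_j|$ bounded below by a constant $b_{\min}>0$. Let $k^*$ be the first step at which OMP has zero residual. Then $k^*/n\to t_\infty$ in probability. If $t_\infty<1$, OMP returns $\bbeta$ exactly with probability tending to one. If $t_\infty=1$, then for every $x<1$ it still misses a positive proportion of the support after $xn$ steps, with probability tending to one.
\end{corollary}

\section{Discussion}

With independent Gaussian predictors and $p$ proportional to $n$, the noise fitted and the signal missed by stepwise regression are both determined by one diffusion and its exit boundary. The naive estimator reads the clock of that diffusion. RCV reads the noise variance plus the signal that has not yet exited.

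All our results use Gaussian data. Theorem 1 allows any covariance, but the limits assume independent predictors. Theorem 2 and Corollary 2 are proved only for OMP, because FS also uses the column norms and is not covered by Theorem 1. We characterize the solution of (\ref{fb}) but have no closed form for it. Limits for correlated or non-Gaussian designs, for procedures with deletion steps, and for the prediction risk of the fit remain open.

\appendix
\section*{Appendix}

\subsection*{Notation and conditions}

\begin{description}
\item[(A1)] The rows of $\bX$ are independent $N(0,\Sigma)$. The noise $\beps\sim N(0,\sigma^2I_n)$ is independent of $\bX$, and $\bbeta$ is nonrandom.
\item[(A2)] $\Sigma=I_p$, and $\sigma>0$ and $\theta\ge0$ are fixed. We have $\beta_j^2=\theta/s$ for $s$ indices and $\beta_j=0$ otherwise. Moreover $s\to\infty$, $L=\log(p/s)\to\infty$ and $n/(2sL)\to\alpha\in(0,\infty)$.
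\item[(A3)] $\Sigma=I_p$, $\sigma$ is fixed and $p/n\to\gamma\in(1,\infty)$. The numbers $b_j=\sqrt n\beta_j$ satisfy $|b_j|\le K$, and their empirical law converges to $\pi$. Moreover $\sigma^2+\gamma Eb^2>0$.
\end{description}
The letters $c,C$ denote positive constants that may change from line to line. Besides basic stochastic calculus, we use four standard facts.
\begin{description}
\item[(F1)] If $\bX$ has independent standard normal entries and $p/n\to\gamma>1$, the $n$ singular values of $\bX/\sqrt n$ lie within $1+o_P(1)$ of $\sqrt\gamma$ (Davidson and Szarek, 2001).
\item[(F2)] For martingale differences $d_k$ and $q\ge2$,
\[
E\max_m\Big|\sum_{k\le m}d_k\Big|^q\le C_q\Big[E\Big\{\sum_kE(d_k^2\mid\text{past})\Big\}^{q/2}+\sum_kE|d_k|^q\Big]
\]
(Burkholder, 1973).
\item[(F3)] Suppose vector martingales start at zero, their predictable covariations converge in probability to $\tau I$, and the sum of the fourth moments of their jumps tends to zero. Then they converge in law to standard Brownian motion, independent in the limit of the initial data (Ethier and Kurtz, 1986, Section 7.1).
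\item[(F4)] Integrating a jointly log-concave function over one argument, against Lebesgue measure or a Gaussian measure, gives a log-concave function (Borell, 1974).
\end{description}

\subsection*{A.1. Proof of Theorem 1}

Let $\bD=(\by,\bX)$, with columns $\bD_0,\dots,\bD_p$, and set $j_0=0$. Let $V_k$ be the span of the columns indexed by $A_k$, with $V_{-1}=\{0\}$ and $A_{-1}=\emptyset$. Write the projection of $\bD_{j_k}$ onto $V_{k-1}^\perp$ as $\rho_k\bu_k$, where $\rho_k>0$ and $\|\bu_k\|=1$. Put $g_k=\bD^T\bu_k$.

The vector $\tilde\br_k=\sqrt n\,\br_k/\RSS_k$ is the only vector of $V_k$ that is orthogonal to $\bX_{S_k}$ and has $\by^T\tilde\br_k=\sqrt n$. It satisfies $\|\tilde\br_k\|^2=\tau_k$ and $\bD^T\tilde\br_k=z_k$. Hence $\tilde\br_k=\tilde\br_{k-1}+a_k\bu_k$, and
\begin{equation}\label{rec}
z_k=z_{k-1}+a_kg_k,\qquad\tau_k=\tau_{k-1}+a_k^2,\qquad a_k=-z_{k-1,j_k}/\rho_k .
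\end{equation}
Also $\tilde\br_0=a_0\bu_0$, with $a_0=\sqrt n/\rho_0$.

Let $\mathcal F_k$ be generated by $\bD_{A_k}$ and $g_0,\dots,g_k$. Let $\Gamma^A$ be the conditional covariance of a row given its coordinates in $A$. We claim that, given $\mathcal F_{k-1}$, the projection of $\bD$ onto $V_{k-1}^\perp$ has $n-k$ independent $N(0,\Gamma^{A_{k-1}})$ rows in any $\mathcal F_{k-1}$-measurable orthonormal basis.

The claim holds for $k=0$. Suppose it holds for $k$. The index $j_k$ is $\mathcal F_{k-1}$-measurable, so $\rho_k^2=w_k\chi^2_{n-k}$, where $w_0=\Gamma_{00}$. Regress the projected matrix on its column $j_k$, using the population coefficients $h_k=\Gamma^{A_{k-1}}_{\cdot j_k}/w_k$. The residual matrix is independent of that column and has independent $N(0,\Gamma^{A_k})$ rows. Its components along $\bu_k$ and in $V_k^\perp$ are therefore independent. This proves the claim for $k+1$. It also shows that, given $\mathcal F_{k-1}$ and $\bD_{j_k}$,
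\begin{equation}\label{innov}
g_k=\rho_kh_k+\xi_k,\qquad\xi_k\sim N(0,\Gamma^{A_k}).
\end{equation}

Now $z_{k-1}-z_{k-1,j_k}h_k=\Pi_{A_k}(z_{k-1})$. The linear part of $\Pi_{A_k}$ maps $N(0,\Gamma)$ to $N(0,\Gamma^{A_k})$. So we may write
\[
z_k=\Pi_{A_k}(z_{k-1}+a_k\zeta_k),\qquad z_0=\Pi_{A_0}(a_0\zeta_0),
\]
where $\zeta_k\sim N(0,\Gamma)$ is independent of $a_k$ and the past. Adding a combination of the columns of $\Gamma_{\cdot A_k}$ to $x$ does not change $\Pi_{A_k}(x)$. By induction, $z_k=\Pi_{A_k}(\sum_{l\le k}a_l\zeta_l)$. Given $a_l$ and the past, $a_l\zeta_l$ has the law of a Brownian increment of duration $a_l^2$. This proves (\ref{exact}).

For $\Sigma=I_p$ and $j\notin S_k$, the regression of $X_j$ on $(Y,X_{S_k})$ is $\beta_j(Y-\sum_{i\in S_k}\beta_iX_i)/v_k$. This gives (\ref{iso}) and $w_k=v_k/v_{k-1}$.

\subsection*{A.2. Proof of Theorem 2}

Use (\ref{exact}) and (\ref{iso}), and stop if the clock exceeds a large constant $\bar\tau$. Since $k=o(n)$, we have $w_l\chi^2_{n-l}/n\to1$ in probability, uniformly in $l\le k$. Also $\tau_0v_0\to1$. Put $I=[1/(2v_0),\bar\tau]$ and $M_j=\sup_{\tau\le\bar\tau}|B_j(\tau)|$.

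For an irrelevant variable, $z_{l,j}=B_j(\tau_l)$. For a relevant one, (\ref{iso}) gives, uniformly in $l$ and $j$,
\[
|z_{l,j}|=\sqrt{n\theta/s}\,/v_l+O(M_j)+O_P(1).
\]

Fix a small $\epsilon>0$. Call a relevant variable \emph{exceptional} if $M_j>L^{1/4}$. Call an irrelevant one exceptional if $B_j(\tau)^2>2(1+\epsilon)\tau L$ for some $\tau\in I$. Cover $I$ by intervals whose endpoints have ratio $1+\epsilon/4$. By the reflection principle, an irrelevant variable is exceptional with probability at most $Ce^{-(1+\epsilon/2)L}$. Hence there are $o_P(s)$ exceptional variables, and their values of $L+M_j^2$ sum to $o_P(sL)$. Together, the steps that select them change $\tau_l$ and $v_l$ by $o_P(1)$.

On each interval of the cover, an irrelevant variable has $B_j(\tau)^2\ge2(1-\epsilon)\tau L$ throughout with probability at least $e^{-(1-\epsilon/4)L}$, for large $L$. So, with probability tending to one, more than $k$ of them do so on each interval.

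Let $\epsilon\to0$ slowly. At each step, the largest $z_{l,j}^2$ among the nonexceptional irrelevant variables is $\{2+o_P(1)\}\tau_lL$. Each remaining nonexceptional relevant variable has $z_{l,j}^2=\{2+o_P(1)\}\alpha\theta L/v_l^2$. Selecting one of the latter raises both $\tau_l$ and $1/v_l$ by $\{1+o_P(1)\}\theta/(sv_l^2)$. Selecting one of the former leaves $v_l$ fixed and raises $\log\tau_l$ by $\{1+o_P(1)\}/(\alpha s)$.

Suppose $\alpha\theta>v_0$. By induction, $\tau_l=1/v_l+o_P(1)$ stays below $\alpha\theta/v_l^2$ by a fixed margin. So no nonexceptional irrelevant variable enters until the nonexceptional relevant ones are exhausted. After that, $\log\tau_l$ grows linearly.

Suppose $\alpha\theta<v_0$. Then $v_l=v_0-o_P(1)$ and $\tau_l\ge1/v_0-o_P(1)$, so no nonexceptional relevant variable enters.

In both cases, summing the increments gives the stated limit of $\hat\sigma^2_k=\{1+o(1)\}/\tau_k$. It also shows that a sufficiently large $\bar\tau$ is not reached.

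\subsection*{A.3. Proof of uniqueness in Theorem 3}

Let $(\mu_i,\lambda_i)$, $i=1,2$, be solutions on $[\tau_*,\bar\tau]$, realized with the same $(b,B)$, and let $|b|\le K$. Constants may depend on $\bar\tau$ and the two solutions. Multiplying $(b,B)$ by an independent random sign does not change (\ref{fb}), so we take $\pi$ symmetric. On $[\tau_*/2,\tau_*)$, set $\mu_i=\tau_*$ and $\lambda_i=\infty$.

By lower semicontinuity, $\lambda_i\ge c$ and $|Z_{T_i}|\ge\lambda_i(T_i)$. Thus (\ref{fb}) shows that $T_i$ has no atoms; in particular $\lambda_i(\tau_*)=\infty$. The region $\{|y|<\lambda_i(\tau)\}$ is open and contains a strip around $y=0$. So, for every $b$, the surviving positions at time $\tau$ have as support the closure of $(-\lambda_i(\tau),\lambda_i(\tau))$. The second equation of (\ref{fb}) gives $d(v\mu)=\gamma E(bB_T;T\in d\tau)$. By optional stopping,
\begin{equation}\label{vmu}
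v(\tau)\mu(\tau)=1-\gamma E(bB_\tau;T>\tau).
\end{equation}

\paragraph{Step 1. A weighted tail function.}
Consider three killed processes $Y=bm+B$ with killing time $S$. For $i=1,2,3$, take $(m,S)$ to be $(\mu_1,T_1)$, $(\mu_2,T_2)$ and $(\mu_2,T_1)$, respectively. Let $q^i_b(y,\tau)$ be the density of $Y_\tau$ on $\{S>\tau\}$, given $b$. Then $q^3_b(y,\tau)=q^1_b(y-b\{\mu_2(\tau)-\mu_1(\tau)\},\tau)$. We omit $i$ when a statement covers all three processes.

We use the version of the density given by time reversal. Run the path
\[
\check Y_u=y-b\{m(\tau)-m(u)\}+\check B_{\tau-u}
\]
backward, where $\check B$ is a Brownian motion. Then $q_b(y,\tau)$ is the expectation of the normal density of $Y_{\tau_*/2}$ at $\check Y_{\tau_*/2}$, on the event that the path is not killed at any $u\in[\tau_*/2,\tau]$. This event is convex in $(y,\check B)$, so $q_b(\cdot,\tau)$ is log-concave by (F4). Also $q_b\le Ce^{-y^2/C}$.

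Put $Q=\int q_b\,d\pi$, $J=\int bq_b\,d\pi$ and
\[
W(x,\tau)=\int_x^\infty y^2Q(y,\tau)\,dy .
\]
It\^o's formula gives, in the sense of distributions,
\begin{equation}\label{pde}
\partial_\tau W-\tfrac12\partial_x^2W=H-F,
\end{equation}
where $F(x,\tau)\,d\tau=E(Y_S^2;Y_S>x,S\in d\tau)$ and
\[
H=2xQ+\int_x^\infty Q\,dy+\dot m\Big(x^2J+2\int_x^\infty yJ\,dy\Big).
\]
The function $W$ is continuous, and $W,H,F$ are bounded. For $i=1,2$ and $\tau\ge\tau_*$, put $\kappa_i=(1-t_i)/(2\gamma)\ge\kappa_0>0$. Symmetry and (\ref{fb}) give, for almost every $\tau\ge\tau_*$,
\begin{equation}\label{sink}
F_2=\kappa_2\quad(0<x<\lambda_2),\qquad F_3\le(1+C|\mu_1-\mu_2|)\kappa_1\quad(x>0).
\end{equation}

\paragraph{Step 2. Decay at the boundary.}
We show that for $i=1,2$, all $\tau\le\bar\tau$ and all $r>0$,
\begin{equation}\label{edge}
\int\sup_{|y|\ge\lambda_i(\tau)-r}(1+y^2)q^i_b(y,\tau)\,\pi(db)\le Cr .
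\end{equation}
We begin with a quadratic growth argument familiar from obstacle problems (Caffarelli, 1998). We may assume $z=\lambda_i(\tau)<\infty$ and $r^2\le\tau_*/4$. Let
\[
N(r)=\sup\{W_i(z-r,u):\max(\tau-r^2,\tau_*/2)\le u\le\tau\},\qquad\bar N(r)=\sup_{r'\ge r}\frac{N(r')}{r'^2}.
\]
Let $G_h$ be the $N(0,h)$ density and put $u_0=\tau-2r^2$. By (\ref{pde}), $W_i(\cdot,u)$ is within $Cr^2$ of $G_{u-u_0}*W_i(\cdot,u_0)$ for $u\in[u_0,\tau]$. Since $W_i(z,\tau)=0$,
\[
\int G_{2r^2}(z-y)W_i(y,u_0)\,dy\le Cr^2 .
\]

Let $u\in[\tau-r^2,\tau]$ and $R\ge2$. For $|y-z|\le Rr$, we have $G_{u-u_0}(z-r-y)\le C_RG_{2r^2}(z-y)$. For the other $y$, we have $W_i(y,u_0)\le\bar N(r)(y-z)^2$. A large fixed $R$ therefore gives $N(r)/r^2\le C+\bar N(r)/2$. Since $W_i$ is bounded, $\bar N(r)$ is finite, and it is at most $C$ for $r^2\ge\tau_*/4$. Taking suprema yields $N(r)\le Cr^2$.

Next, ignore killing during $[\tau-r^2,\tau]$. For $z-r\le y\le z$ this gives
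\[
q^i_b(y,\tau)\le\frac Cr\int e^{-(z-y')^2/(4r^2)}q^i_b(y',\tau-r^2)\,dy'.
\]
Multiply by $1+z^2$ and integrate over $b$. Because $z\ge c$, the range $y'<z/2$ contributes at most $Cr$. On the remaining range, $1+z^2\le Cy'^2$, so it contributes at most
$Cr^{-1}\sum_{R\ge1}e^{-(R-1)^2/4}N(Rr)\le Cr$.
The lower boundary follows by symmetry, and (\ref{edge}) is proved.

\paragraph{Step 3. Stability of the densities.}
Suppose $|\lambda_1-\lambda_2|+K|\mu_1-\mu_2|\le\epsilon\le1$ up to time $\tau$, with the convention $|\infty-\infty|=0$. We claim that for $0\le a\le\epsilon$ and all $y$,
\begin{equation}\label{stab}
(1+y^2)\int|q^2_b(y+a,\tau)-q^3_b(y,\tau)|\,\pi(db)\le C\epsilon .
\end{equation}
Represent both densities with the same backward path $\check Y$ started at $y$. Stop it at the first time $\zeta$ at which $|\check Y_\zeta|\ge\lambda_1(\zeta)-2\epsilon$, or else at $\zeta=\tau_*/2$. Neither process is killed before this stop. By the strong Markov property, the difference of the densities is
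\[
E\{q^2_b(\check Y_\zeta+a,\zeta)-q^3_b(\check Y_\zeta,\zeta)\}.
\]

Girsanov's theorem removes the drift. The stopped path then has a law that does not depend on $b$. The likelihood ratio is at most $e^{K|U|}$, where $U$ is a centered Gaussian variable that does not depend on $b$ and has bounded variance. Now integrate the absolute difference over $b$ inside the expectation. The result is at most $C\epsilon/(1+\check Y_\zeta^2)$. This follows from (\ref{edge}) at a boundary stop, and from smoothness of the normal density at $\tau_*/2$. Finally,
$(1+y^2)/(1+\check Y_\zeta^2)\le2(1+\sup|\check B|^2)$,
which proves (\ref{stab}).

\paragraph{Step 4. The drifts separate more slowly than the boundaries.}
Let $\tau^\circ$ be the supremum of the times up to which the solutions agree, and suppose $\tau^\circ<\bar\tau$. They also agree at $\tau^\circ$, since $\mu_i$ is continuous and $T_i$ has no atoms. Write $\lambda^\circ\in(0,\infty]$ for the common value of the boundary there. With suprema over the window $[\tau^\circ,\tau^\circ+h]$, put
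\[
\epsilon=\sup\big(|\lambda_1-\lambda_2|+K|\mu_1-\mu_2|\big),\qquad
D=\sup_\tau E\big\{(1+B_\tau^2)\,|1_{T_1>\tau}-1_{T_2>\tau}|\big\}.
\]
Then $\epsilon\in(0,\infty]$ for every $h>0$. By (\ref{vmu}), on the window,
\begin{equation}\label{muD}
|\mu_1-\mu_2|+|\kappa_1-\kappa_2|\le CD .
\end{equation}
We claim that
\begin{equation}\label{small}
D/\min(\epsilon,1)\to0\qquad\text{as }h\to0 .
\end{equation}

Define
\[
\Psi(z)=\int\sup_{|y|\ge z}(1+y^2)q^1_b(y,\tau^\circ)\,\pi(db).
\]
It is bounded, and it tends to zero as $z\uparrow\lambda^\circ$, by (\ref{edge}) or by the Gaussian tail bound. Let $\omega=Ch+\sup|B_u-B_{\tau^\circ}|$, which bounds the displacement of each process during the window. Let $\lambda_h$ be the infimum of $\lambda_1$ on the window. Lower semicontinuity gives $\lambda_h\to\lambda^\circ$.

If exactly one of $T_1,T_2$ exceeds $\tau$, then both exceed $\tau^\circ$, and the first process $Z=b\mu_1+B$ satisfies
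\[
\Big|\sup_{\tau^\circ\le u\le\tau}\{|Z_u|-\lambda_1(u)\}\Big|\le\epsilon .
\]
Condition on $b$ and on the increments after $\tau^\circ$. The last event then confines $Z_{\tau^\circ}$ to two intervals of length $2\epsilon$, on which $|y|\ge\lambda_h-\omega-\epsilon$. Hence
\[
D\le C\epsilon\,E\{(1+\omega^2)\Psi(\lambda_h-\omega-\epsilon)\}.
\]
So $D/\epsilon\to0$ whenever $h$ and $\epsilon$ both tend to zero. Also $D\to0$ as $h\to0$, whatever the size of $\epsilon$, because the exit times have no atoms. These two facts prove (\ref{small}).

\paragraph{Step 5. Comparison.}
Let $A\ge1$ be a constant chosen below, and put
\[
\epsilon_0=\min\{\kappa_0/2,1/(4A)\},\quad\bar\epsilon=\min(\epsilon,\epsilon_0),\quad a=\bar\epsilon/4,\quad\phi=A\bar\epsilon\le1/4 .
\]
Choose $x_0\in(0,\lambda^\circ)$ close to $\lambda^\circ$, or large if $\lambda^\circ=\infty$. Then choose $h$ small. We can arrange that $\lambda_1,\lambda_2>x_0$ and $D\le\bar\epsilon$ on the window, and that for $x\ge x_0$
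\begin{equation}\label{near}
|H_2|,\,|H_3|\le\epsilon_0,\qquad W_2(x+a,\tau)\le(1-2\phi)W_2(x,\tau).
\end{equation}

For the first bound, ignore killing during the window. This gives
$(1+x^2)Q(x,\tau)\le CE\{(1+\omega^2)\Psi(x_0-\omega)\}$,
which is small. The tail integrals in $H$ are small as well.

For the second bound, $w_b(x)=\int_x^\infty y^2q^2_b(y,\tau)\,dy$ is log-concave on $x\ge0$, by (F4). Uniformly in $b$ and on the window, $w_b(0)\ge c$. Moreover $e^{16Ax_0}w_b(x_0)$ can be made uniformly small, by the Gaussian bound on $q_b$ and the choice of $x_0$ and $h$. So the slope of $\log w_b$ is at most $-16A$ on $x\ge x_0$. The bound follows from $e^{-16Aa}=e^{-4\phi}\le1-2\phi$.

On $x\ge x_0$ we have
\[
|H_2(x+a,\tau)-H_3(x,\tau)|\le C\bar\epsilon,
\]
with $C$ independent of $A$, $x_0$ and $h$. If $\epsilon>\epsilon_0$, this follows from (\ref{near}). Otherwise use (\ref{stab}) for the terms of $H$ outside the integrals, and note that the tail integrals differ by at most $C(D+a)$. Here it matters that processes 2 and 3 have the same drift.

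Now set
\[
\Delta(x,\tau)=W_2(x+a,\tau)-(1-\phi)W_3(x,\tau),\qquad x\ge x_0 .
\]
Where $\Delta>0$, we have $x+a<\lambda_2(\tau)$. There, by (\ref{pde}), (\ref{sink}), (\ref{muD}) and (\ref{near}), almost everywhere
\[
\partial_\tau\Delta-\tfrac12\partial_x^2\Delta\le C\bar\epsilon+\phi\epsilon_0-\kappa_2+(1-\phi)(1+CD)\kappa_1\le C_*\bar\epsilon-\phi\kappa_0/2 .
\]
The constant $C_*$ does not depend on $A$. Taking $A\ge2C_*/\kappa_0$ makes the right side nonpositive.

At time $\tau^\circ$ we have $W_2=W_3$, so $\Delta\le0$ by (\ref{near}). At $x=x_0$,
\[
\Delta\le-\phi W_2(x_0,\tau)+CD\le0
\]
for small $h$, by (\ref{small}) and $W_2(x_0,\tau^\circ)>0$. The right side of (\ref{pde}) is bounded, so the weak derivatives $\partial_\tau\Delta$ and $\partial_x^2\Delta$ are locally square integrable. Both $\Delta$ and $\partial_x\Delta$ have Gaussian tails. Multiplying the differential inequality by $\Delta_+$ and integrating shows that $\int_{x_0}^\infty\Delta_+^2\,dx$ is nonincreasing. Hence $\Delta\le0$ on the window.

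Since $W_3$ vanishes for $x\ge\lambda_1+K|\mu_1-\mu_2|$, we conclude that
\[
\lambda_2\le\lambda_1+K|\mu_1-\mu_2|+\bar\epsilon/4 .
\]
The same holds with the solutions exchanged. Thus $\epsilon\le\bar\epsilon/4+CD\le\bar\epsilon/2$ for small $h$, by (\ref{muD}) and (\ref{small}). This contradicts $0<\bar\epsilon\le\epsilon$, and uniqueness follows.

\subsection*{A.4. Proof of Theorem 4 and of existence in Theorem 3}

Keep the notation of A.1, and fix $\bar\tau>\tau_*$. The identities (\ref{rec}) hold for both rules. Let $\bx_j$ be the projection of $\bX_j$ onto $V_{k-1}^\perp$, and put $\omega_{k,j}=\|\bx_j\|^2/(n-k)$. By (\ref{rec}), at step $k$ FS maximizes $z_{k-1,j}^2/\omega_{k,j}$, while OMP maximizes $z_{k-1,j}^2$.

For OMP, let $\mathcal G_{k-1}$ be $\mathcal F_{k-1}$ with $\bX_{j_k}$ added. For FS, let it be $\mathcal F_{k-1}$ with all the column norms added. In both cases $j_k$, $\rho_k$ and $a_k$ are $\mathcal G_{k-1}$-measurable. Write $E_k$ for expectation given $\mathcal G_{k-1}$.

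Put $c_1=\tau_*(\sqrt\gamma-1)^2/(2\gamma)$, and let $c_2>0$ be a small constant depending on $\bar\tau$. Call step $k$ \emph{regular} if the following $\mathcal G_{k-1}$-measurable conditions hold.
\begin{description}
\item[(R1)] $\tau_{k-1}\le\bar\tau$, $k\le(1-c_2)n$ and $v_k\ge c_2$.
\item[(R2)] $c_1\le\max_{j\ge1}z_{k-1,j}^2\le n^{1/2}$.
\item[(R3)] $|\omega_{k,j}-1|\le n^{-1/8}$ for $j=j_k$. For FS this holds for all $j\notin S_{k-1}$, and also $E_k(\|\beps\|^2/n)^8\le\sigma^{16}+1$.
\end{description}

\begin{lemma}
Let $\eta_{k,j}=g_{k,j}+\beta_j\beta_{j_k}\rho_k/v_k$. At a regular step, uniformly in $i,j\notin S_k$,
\[
E_k\eta_{k,j}=O(n^{-5/8}),\qquad E_k\eta_{k,i}\eta_{k,j}=1_{i=j}+O(n^{-1/8}),\qquad E_k\eta_{k,j}^8\le C .
\]
For FS, also $E_kg_{k,j}^2=\omega_{k,j}+O(n^{-1/2})$.
\end{lemma}

\noindent\emph{Proof.} For OMP, (\ref{innov}) says that the $\eta_{k,j}$ are centered Gaussian with covariance $1_{i=j}-\beta_i\beta_j/v_k$. This gives the claims.

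For FS, put $d=n-k$ and omit the index $k$ from $g$, $\omega$ and $\bu$. Suppose first that $\by$ were independent of $\bX$. Given $\mathcal G_{k-1}$, the vectors $\bx_j$, $j\notin S_{k-1}$, would be independent and uniform on their spheres in $V_{k-1}^\perp$. This follows by induction: conditioning a uniform vector on one coordinate leaves it uniform on a smaller sphere. The actual law is obtained by tilting with $\exp\{-\|\by-\bX\bbeta\|^2/(2\sigma^2)\}$ and a function of $\by$. So the actual conditional law is the uniform product law tilted by
\[
\exp\{-\|\be\|^2/(2\sigma^2)\},\qquad\be=-\sum_{j\notin S_{k-1}}\beta_j\bx_j .
\]
The vector $\be$ is the projection of $\beps$ onto $V_{k-1}^\perp$.

Given the other vectors, $\bx_j$ is uniform tilted by $\exp(\psi^T\bx_j)$, where $\psi=\beta_j(\be+\beta_j\bx_j)/\sigma^2$. This $\psi$ depends only on the other vectors, and $\|\psi\|\le C(1+\|\beps\|/\sqrt n)$. The uniform law has moment generating function between $1$ and $\exp(\omega_j\|\cdot\|^2/2)$. Hence each unit projection of $\bx_j$ has $q$th absolute moment at most $C_q(1+\|\psi\|^2)^q$ under the tilt. Apply this along $\bu$ and along $\be+\beta_j\bx_j$, and use (R3). We obtain
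\[
E_kg_j^8\le C\quad(j\notin S_k),\qquad E_k(\bx_j^T\be)^4\le Cn^2\quad(j\notin S_{k-1}).
\]
Taking $j=j_k$ shows that $E_k(\bu^T\be)^4\le C$.

For $j\notin S_k$ and a smooth function $f$ of the vectors, integration by parts on the sphere of $\bx_j$ gives
\[
\frac{d-1}{\|\bx_j\|^2}E_k(g_jf)=E_k\Big\{\Big(\bu-\frac{g_j\bx_j}{\|\bx_j\|^2}\Big)^T\Big(\nabla_jf+\frac{f\beta_j\be}{\sigma^2}\Big)\Big\}.
\]
The choice $f=g_i$ gives $E_kg_ig_j=\omega_j1_{i=j}+O(n^{-1/2})$. The choice $f=1$ gives
\[
E_kg_j=\beta_j\sigma^{-2}\{E_k\bu^T\be+O(n^{-1/8})\}.
\]
Substitute this into the identity $\bu^T\be=-\beta_{j_k}\rho_k-\sum_{j\notin S_k}\beta_jg_j$. It yields
$E_k\bu^T\be=-\sigma^2\beta_{j_k}\rho_k/v_k+O(n^{-1/8})$,
and the lemma follows. \hfill$\Box$

\paragraph{Step 1. The Brownian paths.}
Stop just before the first irregular step. Define
\begin{equation}\label{muk}
\mu_0=1/v_0,\qquad\mu_k=\mu_{k-1}+\frac{b_{j_k}z_{k-1,j_k}}{nv_k}.
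\end{equation}
For $j\notin S_k$, put $B^n_j(\tau_k)=z_{k,j}-b_j\mu_k$. By (\ref{rec}), this has increments $a_k\eta_{k,j}$. From the step at which $j$ is selected, replace $\eta_{k,j}$ by independent standard normal variables. Interpolate linearly in the clock. If the stop occurs before time $\bar\tau$, continue with independent Brownian motions.

Given $\by$, the initial values $B^n_j(\tau_0)$ are centered Gaussian with covariance $\tau_0(1_{i=j}-\beta_i\beta_j/v_0)$. Since $\tau_0\to\tau_*$ in probability, we translate the clock by $\tau_*-\tau_0$ when taking limits.

At regular steps,
\begin{equation}\label{steps}
\frac{c_1}{2(n-k)}\le\tau_k-\tau_{k-1}\le Cn^{-1/2},\qquad|\mu_k-\mu_{k-1}|\le C(\tau_k-\tau_{k-1}).
\end{equation}
So $k/n$ and $\mu_k$ are uniformly Lipschitz functions of the clock. Also $\sum a_k^2\le\bar\tau+1$ and $\sum a_k^4=O(n^{-1/2})$. By Lemma 1, the total predictable drift of $B_j^n$ is at most $Cn^{-5/8}\sum|a_k|=O(n^{-1/8})$. By (F2),
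\begin{equation}\label{mom}
E\sup_\tau|B_j^n(\tau)|^8\le C .
\end{equation}
By Lemma 1 and (F3), any sequence of pairs $(B^n_i,B^n_j)$ with $i\ne j$ converges to two independent Brownian motions observed on $[\tau_*,\bar\tau]$. Compute the mean and variance of the average of a bounded Lipschitz test function. This shows that the empirical law of $(b_j,B^n_j)$ converges in probability to the law of $(b,B)$.

\paragraph{Step 2. Regularity persists.}
We show that, with probability tending to one, the first irregular step has $\tau_{k-1}>\bar\tau$. Suppose the earlier steps are regular and $\tau_{k-1}\le\bar\tau$.

Summing the lower bound in (\ref{steps}) gives $k\le(1-c_2)n$ for small $c_2$. If $\sigma>0$, then $v_k\ge\sigma^2$. If $\sigma=0$, then $\RSS_{k-1}\le\|\bX\|^2v_{k-1}$, so $v_k\ge c_2$ by (F1). This gives (R1).

The lower bound in (R2) follows from (F1) and $\sum_{j\ge1}z_{k-1,j}^2=\|\bX^T\tilde\br_{k-1}\|^2$. The upper bound follows from (\ref{mom}), the boundedness of $\mu_k$, and a union bound over $j$.

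For OMP, (R3) follows from $\rho_k^2=w_k\chi^2_{n-k}$ and $w_k=1+O(1/n)$. For FS,
\[
\omega_{k+1,j}-\omega_{k,j}=\frac{\omega_{k,j}-g_{k,j}^2}{n-k-1}.
\]
By Lemma 1, this increment has conditional mean $O(n^{-3/2})$ and conditional fourth moment $O(n^{-4})$. By (F2), the largest cumulative change has fourth moment $O(n^{-2})$. Also $\max_j|\omega_{1,j}-1|=O_P(n^{-1/4})$. A union bound gives the first part of (R3). The second part follows from Doob's inequality, since $(\|\beps\|^2/n)^8\to\sigma^{16}$ in $L^1$.

\paragraph{Step 3. Every limit is a solution.}
Put $T_j=\tau_{k-1}$ if $j=j_k$ is selected at a regular step, and $T_j=\bar\tau$ otherwise. The interpolated $\mu_k$ and the empirical law of $(b_j,B_j^n,T_j)$ are jointly tight. Take a subsequential limit, realize the convergence almost surely, and fix an outcome. We obtain a Lipschitz function $\mu$ with $\mu(\tau_*)=\tau_*$, and a law of $(b,B,T)$ with the correct marginal for $(b,B)$. Define $Z$, $t$ and $v$ as in Section 3, for $\tau<\bar\tau$.

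By (\ref{steps}), $t$ is Lipschitz with $t(\tau_*)=0$, so $T$ has no atoms below $\bar\tau$. By (R1), $t\le1-c_2$ and $v\ge c_2$. Sum the identities
\[
\frac{z_{k-1,j_k}^2}n=\frac{\rho_k^2}n(\tau_k-\tau_{k-1}),\qquad
\frac{b_{j_k}z_{k-1,j_k}}n=v_k(\mu_k-\mu_{k-1}),
\]
which come from (\ref{rec}) and (\ref{muk}). By (R3), $\rho_k^2/n=1-k/n+o(1)$, and (\ref{mom}) gives uniform integrability. In the limit we obtain (\ref{fb}).

It remains to show that $T$ is the exit time from a boundary. By (R3), the selected score is at least $1-o(1)$ times every remaining score in absolute value. Let $(Z',T')$ be an independent copy of $(Z,T)$. The portmanteau theorem, applied to the products of the empirical laws, gives
\begin{equation}\label{greedy}
P(T<T',\ |Z_T|<|Z'_T|)=0 .
\end{equation}

Define $\lambda(\tau)$ as the essential supremum of $|Z_\tau|$ on $\{T>\tau\}$. It is positive, because $P(T>\tau)>0$ and $Z_\tau$ has a density. It is lower semicontinuous, by continuity of the paths and Fatou's lemma. By (\ref{greedy}) and Fubini's theorem, $|Z_T|\ge\lambda(T)$ almost surely on $\{T<\bar\tau\}$. For each $\tau$, the event $\{T>\tau,|Z_\tau|>\lambda(\tau)\}$ is open and null, so it misses the support of the law. Hence, almost surely, $|Z_u|\le\lambda(u)$ for all $u<T$.

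With $M=\sup_{\tau_*\le u\le\tau}\{|Z_u|-\lambda(u)\}$, we therefore have, up to null sets,
\[
\{M<0\}\subset\{T>\tau\}\subset\{M\le0\}.
\]
Given $b$ and the increments after $\tau_*$, at most two values of $Z_{\tau_*}$ make $M=0$. So $P(M=0)=0$, and $T$ is the exit time from $\lambda$.

Every limit is thus a solution on $[\tau_*,\bar\tau)$. By A.3 all the limits coincide, so convergence holds in probability. Since $\bar\tau$ is arbitrary, and every admissible $\pi$ arises from some coefficient sequence, a solution exists on $[\tau_*,\infty)$. The first equation of (\ref{fb}) shows that $t$ is strictly increasing. Hence $k/n\to t(\tau)$ implies $\tau_k\to\tau$. The limits in Theorem 4 now follow from the convergence of the empirical law.

\subsection*{A.5. Proof of the last claim of Theorem 3 and of the corollaries}

Let $\RSS(S)$ be the residual sum of squares on a fixed set $S$, and put $v_S=\sigma^2+\sum_{j\notin S}\beta_j^2$. Then $\RSS(S)$ has the law of $v_S\chi^2_{n-|S|}$. For $cn<m$ we have $P(\chi_m^2\le cn)\le(ecn/m)^{m/2}$. Take a union bound over at most $2^p$ sets. For each $x<1$ this gives $c_x>0$ such that, with probability tending to one,
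\begin{equation}\label{unif}
\RSS(S)\ge c_xnv_S\qquad\text{for all }|S|\le xn .
\end{equation}
If $\sigma>0$, then $\tau_k\le1/(c_x\sigma^2)$ for all $k\le xn$. By Theorem 4, $t_\infty\ge x$. Hence $t_\infty=1$.

The first limit in Corollary 1 is immediate from Theorem 4. For the second, a half sample satisfies (A3) with $2\gamma$ and $b/\sqrt2$, and $k/(n/2)\to2x$. Given the set $S$ selected on one half, the refitted estimate has the law of $v_S\chi^2_{n/2-k}/(n/2-k)$. Theorem 4 gives its limit. That limit exceeds $\sigma^2$ unless $b=0$ almost surely, because every value of $b$ survives with positive probability.

For Corollary 2, Theorem 4 gives $k^*/n\ge t_\infty-o_P(1)$. If $t_\infty=1$, the conclusions follow from $k^*\le n$ and $v(\tau)>0$.

Suppose $t_\infty<1$, and fix $x\in(t_\infty,1)$. Work on the event that (\ref{unif}) holds and $\max_j\|\bX_j\|^2\le2n$. While $k\le xn$ and $\RSS_k>0$,
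\[
c_xnv_k\le\RSS_k=\sum_{j\notin S_k}\beta_j\bX_j^T\br_k\le\frac{\sqrt n\,v_k}{b_{\min}}\max_j|\bX_j^T\br_k| .
\]
So each such step lowers the residual sum of squares by at least $c_x^2b_{\min}^2/2$. At step $\lfloor nt(\tau)\rfloor$, the residual sum of squares is at most $2n/\tau$ with probability tending to one. For large $\tau$, it therefore vanishes within $4n/(\tau c_x^2b_{\min}^2)+1$ further steps, which is before step $xn$. Letting $\tau\to\infty$ gives $k^*/n\to t_\infty$.

Finally, (\ref{unif}) shows that $v_{k^*}=0$, so $S_{k^*}$ contains the support of $\bbeta$. The selected columns are almost surely linearly independent, and least squares returns $\bbeta$.

\end{document}
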